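\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\HB}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\h}{\mathfrak h}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
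\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Oo}{O_{\mathrm{odd}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[One-axis twisting approximation]{One-Axis Twisting Approximation of Interacting Bosons in the Gross--Pitaevskii Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosons with two internal states on the three-dimensional torus, with repulsive interactions $N^2V_{\sigma\tau}(Nx)$, after a $\pi/2$ pulse. Our main result is a norm approximation of the exact dynamics by the one-axis twisting model of Kitagawa and Ueda. For $t=o(\sqrt N)$, the collective spin and the Bogoliubov excitations evolve independently. For almost all scattering lengths in the linearly stable range, the approximation extends to $t\le N^{3/2-\varepsilon}$ once an explicit dephasing term is added. We deduce spin squeezing in probability at the rate $N^{-2/3}$, the collapse of the relative phase at times of order $\sqrt N$, and its revival at times of order $N$. For a gas prepared in its ground state, we compute the height of the revivals and show that they are complete exactly when the two intraspecies scattering lengths agree. The main ingredients are a factorization of the excitation Hamiltonian, a collapsing estimate, and a finite iteration in Fock space that is differentiable in the population imbalance.
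\end{abstract}
\maketitle

\section{Introduction}

We study $N$ bosons with internal states $\sigma\in\{1,2\}$ on the torus $\T=\R^3/\Z^3$. Their wave function is symmetric in the variables $\bx_j=(x_j,\sigma_j)$ and solves
\begin{equation}\label{schr}
 i\partial_t\Psi_N=H_N\Psi_N,\qquad
 H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V_{N,\sigma_i\sigma_j}(x_i-x_j),
\end{equation}
where $V_{N,\sigma\tau}(x)=N^2V_{\sigma\tau}(Nx)$. This is the Gross--Pitaevskii scaling, in which the range and the scattering length of the interaction are both of order $N^{-1}$.

Our goal is to derive from \eqref{schr} the standard description of the following experiment. A condensate is prepared in the state $\sigma=1$, a short pulse puts every atom in the state $\be=2^{-1/2}(1,1)$, and the gas is left to evolve. In the physics literature one keeps a single spatial mode for each internal state. The gas then becomes a spin $\mathbf J$ of length $N/2$ with the \emph{one-axis twisting} Hamiltonian
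\begin{equation}\label{oat}
 H_{\rm tw}=\omega J_z+\frac{\chi}{N}J_z^2 .
\end{equation}
The model was analyzed by Kitagawa and Ueda \cite{KU} and applied to condensates by S\o rensen, Duan, Cirac and Zoller \cite{SDCZ}. It underlies the experiments \cite{Gross,Riedel} on interferometry below the shot noise limit.

The model \eqref{oat} has three time scales. At $t\sim N^{1/3}$ the variance of one spin component drops from $N/4$ to order $N^{1/3}$. At $t\sim N^{1/2}$ the relative phase of the two components collapses. At $t\sim N$ the phase revives, and halfway to the revival the gas is in a macroscopic superposition \cite{YS,LY,WWG}. Whether these predictions survive the presence of the other modes has been studied by formal Bogoliubov expansions. Sinatra, Witkowska, Dornstetter, Li and Castin \cite{SWDLC} found that the excitations act on the spin as a random rotation. Paw\l owski, Fadel, Treutlein, Castin and Sinatra \cite{PFTCS} computed their effect on the revivals.

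The rigorous theory has mostly concerned much shorter times. The Gross--Pitaevskii equation was derived in \cite{ESY,Pickl,BdOS,BS}, and its two-component versions in \cite{MO,CLS}. Norm approximations for the less singular potentials $N^{3\beta-1}V(N^\beta x)$, $\beta<1$, were obtained in \cite{GM,BCS,CZ}, and Caraci, Oldenburg and Schlein \cite{COS} reached $\beta=1$. Without dispersion, the error bounds of these methods grow at least exponentially in time, which restricts them to $t\lesssim\log N$.

The closest result on longer times is due to Benedikter, Boccato and Morellini \cite{BBM}. For one component on the torus, in the mean-field scaling $\beta=0$ and for sufficiently regular potentials, they prove
\[
 \|\psi_{\rm exact}(t)-\psi_{\rm Bogoliubov}(t)\|\le C|t|N^{-1/2}
\]
for data with finitely many excitations over the constant condensate. In that setting the condensate has no dynamics of its own. To our knowledge, none of the three predictions above has been derived from a continuum many-body Schr\"odinger equation with short-range interactions.

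We derive all three in the Gross--Pitaevskii regime. The main difficulty is the required precision. The pulse populates about $\sqrt N$ sectors with different numbers of atoms in the state $1$. To reach $t\sim N$, the energies in these sectors must be compared up to $o(N^{-1})$, whereas the Bogoliubov theory of \cite{BBCS,HST} determines the excited levels up to $O(N^{-1/4})$. We therefore construct approximate invariant subspaces to arbitrary order, together with bounds on their derivative in the population imbalance.

\section{Background and Main Results}

\subsection{Notations and Earlier Results}
We assume that $V_{\sigma\tau}=V_{\tau\sigma}$ is bounded, non-negative, radial, compactly supported and not zero. Let $f_{\sigma\tau}=1-w_{\sigma\tau}$ solve $(-2\Delta+V_{\sigma\tau})f_{\sigma\tau}=0$ on $\R^3$ with $f_{\sigma\tau}\to1$ at infinity. Then $0\le f\le1$ and $w=(8\pi|\cdot|)^{-1}*(Vf)$. We set
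\[
 g_{\sigma\tau}=\int V_{\sigma\tau}f_{\sigma\tau}=8\pi a_{\sigma\tau}>0,
\]
where $a_{\sigma\tau}$ is the scattering length.

Let $\h=L^2(\T;\C^2)$, let $Q$ be the projection onto functions with mean zero, and let $\cF$ be the bosonic Fock space over $\h_+=Q\h$, with vacuum $\Omega$. The annihilation operators on $\cF$ are $b_p=(b_{p1},b_{p2})$ in momentum space and $b_\bx$ in position space. Sums over $p$ run over $2\pi\Z^3\setminus\{0\}$. For $2\times2$ matrices $M_p$ we write $\dG(M_p)=\sum_pb_p^*\cdot M_pb_p$. We put $K=\dG(p^2)$, $\cN_\sigma=\sum_pb^*_{p\sigma}b_{p\sigma}$ and $\cN=\cN_1+\cN_2$. For real symmetric matrices $\theta_p=\theta_{-p}$ with $\theta\in\ell^2$, the Bogoliubov transformation
\[
 T(\theta)=\exp\Big(\frac12\sum_pb_p^*\cdot\theta_pb^*_{-p}-{\rm h.c.}\Big)
\]
satisfies $T^*b_pT=\cosh\theta_p\,b_p+\sinh\theta_p\,b_{-p}^*$.

The collective spin $\mathbf S$ is half the sum of the Pauli vectors of the atoms. The component $S_z$ commutes with $H_N$. On the sector $S_z=m$ there are $N_1=N/2+m$ and $N_2=N/2-m$ atoms in the two states. Following \cite{LNSS}, let $U_m$ be the map that forgets the occupation numbers of the two zero-momentum modes. It is unitary from this sector onto $\one(\cN_1\le N_1,\cN_2\le N_2)\cF$. Together these maps form an isometry
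\[
 \cU=\bigoplus_mU_m:\ \h^{\otimes_sN}\to\C^{N+1}\otimes\cF .
\]
On $\C^{N+1}$ we use the basis $|m\rangle$ and the spin matrices
\[
 J_z|m\rangle=m|m\rangle,\qquad J_+|m\rangle=\sqrt{(N_1+1)N_2}\,|m+1\rangle .
\]
The spin coherent state is $\zeta_N(m)=2^{-N/2}\binom{N}{N_1}^{1/2}$.

The following theorem is used only to identify the initial state of a gas prepared in its ground state.

\begin{theorem}[\cite{BBCS}; Theorem 1 of \cite{HST} and the remark after it]\label{HST}
Consider \eqref{schr} with one internal state, and write $g=8\pi a$. Let $\varphi$ be the solution with mean zero of $Q(-2\Delta\varphi+V_N(1+\varphi))=0$, and let $8\pi a_N=N\int_\T V_N(1+\varphi)$. Then $a_N\to a$, and the ground state energy is
\[
 4\pi a_N(N-1)+\frac12\sum_p\Big[\sqrt{p^4+2gp^2}-p^2-g+\frac{g^2}{2p^2}\Big]+o(1).
\]
The ground state is simple, and the gap above it is bounded below uniformly in $N$.
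\end{theorem}

\subsection{The Effective Hamiltonians}
The constants in \eqref{oat} are
\[
 \omega=\tfrac12(g_{11}-g_{22}),\qquad \chi=\tfrac12(g_{11}+g_{22}-2g_{12}).
\]
A direct summation gives, for real $c_1,c_2$ and $\zeta=e^{-i(c_1J_z+c_2J_z^2)}\zeta_N$,
\begin{equation}\label{cos}
 \ip{\zeta}{J_+\zeta}=\tfrac N2e^{ic_1}\cos^{N-1}c_2 .
\end{equation}
We also need the formula of \cite{KU} for the least value of $\|\mathbf n\cdot\mathbf J\zeta\|^2$ over unit vectors $\mathbf n\perp(\cos c_1,\sin c_1,0)$. This value is
\[
 \tfrac N4\Big(1+\tfrac{N-1}4\big(\mathsf a-\sqrt{\mathsf a^2+\mathsf b^2}\big)\Big),\qquad
 \mathsf a=1-\cos^{N-2}2c_2,\quad \mathsf b=4\sin c_2\cos^{N-2}c_2 .
\]
For $c_2=\kappa N^{-2/3}$ with $\kappa\ne0$ fixed, it equals
\begin{equation}\label{KU}
 \tfrac14N^{1/3}\big(\kappa^{-2}+\tfrac16\kappa^4+o(1)\big).
\end{equation}

We treat the imbalance $y=m/N$ as a continuous parameter, and put $\varrho_1=\frac12+y$, $\varrho_2=\frac12-y$ and $N_\sigma=N\varrho_\sigma$. The matrix
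\[
 G(y)=\big(g_{\sigma\tau}\sqrt{\varrho_\sigma\varrho_\tau}\big)_{\sigma,\tau}
\]
has simple eigenvalues $\lambda_+(y)>\lambda_-(y)$, with smooth real orthonormal eigenvectors $\be_\pm(y)$. Throughout the paper we assume the linear stability condition
\begin{equation}\label{stab}
 \lambda_-(0)>-2\pi^2 .
\end{equation}
It holds in particular for every miscible gas, that is, if $a_{12}^2\le a_{11}a_{22}$. For small $y$ we define
\[
 \varepsilon_{p,\pm}(y)=\sqrt{p^4+2p^2\lambda_\pm(y)},\qquad
 \D(y)=\sum_{p,\pm}\varepsilon_{p,\pm}(y)\,n_{p,\pm},
\]
where $n_{p,\pm}$ is the number operator of the mode $\be_\pm(0)\cdot b_p$. Let $T_\infty=T(\theta^\infty)$ with $\theta_p^\infty=-\frac14\log(1+2G(0)/p^2)$, and set
\[
 \HB=T_\infty\D(0)T_\infty^*,\qquad D_1=T_\infty\D'(0)T_\infty^*,\qquad D_2=\tfrac12T_\infty\D''(0)T_\infty^* .
\]
Here $\HB$ is the Bogoliubov Hamiltonian. It has discrete spectrum and commutes with $D_1$ and $D_2$.

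We call $g$ \emph{non-resonant} if the numbers $\sqrt{\rho^2+2\rho\lambda_\pm(0)}$, indexed by the sign and by the distinct values $\rho$ of $p^2$, are linearly independent over $\mathbb Q$. In that case $\cN$ and $\D(y)$ are scalars on each eigenspace of $\D(0)$.

\begin{remark}
Almost every $g$ satisfying \eqref{stab} is non-resonant, and the same holds within the plane $g_{11}=g_{22}$. Indeed, the functions $1$ and $\lambda\mapsto\sqrt{\rho^2+2\rho\lambda}$ are linearly independent, because the branch points are distinct. Each of the countably many rational relations therefore confines $(\lambda_+,\lambda_-)$ to a null set. In both cases the map $g\mapsto(\lambda_+,\lambda_-)$ is a submersion.
\end{remark}

\subsection{Main Results}
We consider normalized solutions of \eqref{schr} such that, for some fixed $\xi\in\cF$,
\begin{equation}\label{data}
 \|\cU\Psi_N(0)-\zeta_N\otimes\xi\|\to0 .
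\end{equation}
No regularity or moment condition is imposed on $\xi$. The product state $\Psi_N(0)=\be^{\otimes N}$ satisfies \eqref{data} with $\xi=\Omega$. Proposition \ref{ground} below covers the pulsed ground state.

\begin{theorem}\label{thm1}
Assume \eqref{stab} and \eqref{data}. There are real numbers $\cE_N$ such that, whenever $t_N=o(\sqrt N)$,
\[
 \sup_{|t|\le t_N}\big\|\cU\Psi_N(t)-e^{-it\cE_N}\,e^{-itH_{\rm tw}}\zeta_N\otimes e^{-it\HB}\xi\big\|\to0 .
\]
Moreover, for every $M>0$,
\begin{equation}\label{tight}
 \lim_{k\to\infty}\limsup_{N\to\infty}\sup_{|t|\le N^M}\|\one(\cN>k)\,\cU\Psi_N(t)\|=0 .
\end{equation}
\end{theorem}

On longer time scales the excitations act back on the spin.

\begin{theorem}\label{thm2}
Assume in addition that $g$ is non-resonant. There are numbers $\omega_N=\omega+O(N^{-1})$ and $\chi_N=\chi+O(N^{-1})$, and self-adjoint operators $r_N$ on $\cF$ commuting with $\HB$, with the following property. If
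\[
 H_{\rm eff}=\cE_N+\omega_NJ_z+\frac{\chi_N}NJ_z^2+\HB+r_N+\frac{J_z}{N}D_1+\frac{J_z^2}{N^2}D_2,
\]
then for every $\gamma<\frac32$,
\[
 \sup_{|t|\le N^\gamma}\big\|\cU\Psi_N(t)-e^{-itH_{\rm eff}}(\zeta_N\otimes\xi)\big\|\to0 .
\]
\end{theorem}

The operator $r_N$ tends to zero on each eigenspace of $\HB$, and it does not enter any of the formulas below. The term $J_zD_1/N$ is the dephasing term predicted in \cite{SWDLC}.

We now state the consequences for the true collective spin $\mathbf S$. The coherence between the two components is measured by
\[
 \cC_N(t)=\frac2N\ip{\Psi_N(t)}{(S_x+iS_y)\Psi_N(t)} .
\]

\begin{cor}[Collapse and revival]\label{cor1}
Assume \eqref{stab} and \eqref{data}.
\begin{enumerate}
\item[(a)] If $t_N=o(N)$, then $\cC_N(t)=e^{i\omega t}\cos^{N-1}(\chi t/N)+o(1)$ uniformly in $|t|\le t_N$. In particular $|\cC_N(s\sqrt N)|\to e^{-\chi^2s^2/2}$.
\item[(b)] If $g$ is non-resonant and $\gamma<\frac32$, then uniformly in $|t|\le N^\gamma$,
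\[
 \cC_N(t)=e^{i\omega_Nt}\cos^{N-1}(\chi_Nt/N)\,\cR(t/N)+o(1),\qquad \cR(s)=\ip{\xi}{e^{isD_1}\xi}.
\]
In particular, if $\chi\ne0$, then $|\cC_N(\pi jN/\chi_N)|\to|\cR(\pi j/\chi)|$ for every $j\in\Z$.
\end{enumerate}
\end{cor}

\begin{cor}[Spin squeezing]\label{cor2}
Assume \eqref{stab} and \eqref{data}, and let $t=sN^{1/3}$ with $\chi s\neq0$. Then $e^{-i\omega t}\cC_N(t)\to1$. There are unit vectors $\mathbf n_N\perp(\cos\omega t,\sin\omega t,0)$ such that, for every $L>0$,
\[
 \limsup_{N\to\infty}\Big\langle\Psi_N(t),\min\Big\{\frac{4(\mathbf n_N\cdot\mathbf S)^2}{N^{1/3}},L\Big\}\Psi_N(t)\Big\rangle\le\frac1{(\chi s)^2}+\frac{(\chi s)^4}6 .
\]
\end{cor}

The least value of the right side is $3^{2/3}/2$, the constant of Kitagawa and Ueda. Our last result makes $\cR$ explicit for the experiment described in the introduction.

\begin{prop}\label{ground}
Assume \eqref{stab}. Let $\psi_N$ be the one-component ground state for the potential $V_{11}$, with a suitable phase, and let $\Psi_N(0)=\psi_N\otimes\be^{\otimes N}$. Then \eqref{data} holds with $\xi=T(\theta^0)\Omega$, where $\theta_p^0=-\frac14\log(1+2g_{11}/p^2)\,|\be\rangle\langle\be|$. Define
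\[
 M_p=e^{-\theta_p^\infty}e^{2\theta_p^0}e^{-\theta_p^\infty},\quad Z_p=\frac{M_p-1}{M_p+1},\quad
 u_p=\sum_\pm e^{is\varepsilon'_{p,\pm}(0)}|\be_\pm(0)\rangle\langle\be_\pm(0)| .
\]
Then
\begin{equation}\label{product}
 \cR(s)=\prod_{\{p,-p\}}\frac{\det(1-Z_p^2)}{\det(1-Z_pu_pZ_pu_p)},\qquad \inf_{s\in\R}|\cR(s)|>0 .
\end{equation}
If $a_{11}=a_{22}$, then $\cR\equiv1$. If $a_{11}\ne a_{22}$ and $g$ is non-resonant, then $|\cR(s)|<1$ for all $s\ne0$.
\end{prop}

Thus, for non-resonant $g$ with $\chi\neq0$, the revivals always occur. They are complete, as \eqref{oat} predicts, if and only if $a_{11}=a_{22}$.

\begin{remark}[Sharp time scales]
By \eqref{tight}, the one-particle density matrix is asymptotically the projection onto constant functions times
$\frac12\left(\begin{smallmatrix}1&\overline{\cC_N}\\ \cC_N&1\end{smallmatrix}\right)$.
The Gross--Pitaevskii system predicts $\cC_N=e^{i\omega t}$. For $\chi\ne0$ it is therefore correct for $t=o(\sqrt N)$ and wrong at $t=s\sqrt N$, $s\neq0$.

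The range in Theorem \ref{thm1} is also sharp. Let $g$ be non-resonant, and let $\mathsf P$ be the spectral distribution of $D_1$ in $\xi$. By Theorem \ref{thm2}, the purity of the reduced state on $\C^{N+1}$ at $t=s\sqrt N$ tends to
\[
 \sum_{d,d'}\mathsf P(d)\mathsf P(d')e^{-s^2(d-d')^2/4}.
\]
This is less than $1$ in the last case of Proposition \ref{ground}, so no product vector approximates the state.
\end{remark}

\begin{remark}[Cat states]
Let $N$ be even, $\chi\neq0$ and $t=\pi N/(2\chi_N)$. We have $e^{-i\pi J_z^2/2}=2^{-1/2}(e^{-i\pi/4}+e^{i\pi/4}e^{i\pi J_z})$. Theorem \ref{thm2} thus gives
\[
 \cU\Psi_N(t)=2^{-1/2}\big(e^{-i\pi/4}\phi_N+e^{i\pi/4}e^{i\pi J_z}\phi_N\big)+o(1),
\]
where $\phi_N$ evolves under $H_{\rm eff}-\chi_NJ_z^2/N$. If $a_{11}=a_{22}$, then $D_1=0$, and \eqref{cos} gives $|\ip{\phi_N}{J_+\phi_N}|=\frac N2(1-o(1))$. The two terms are then fully polarized in opposite directions.
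\end{remark}

\begin{remark}
Corollary \ref{cor2} is a statement about the distribution of measurement outcomes. We do not bound the untruncated variance, since \eqref{data} allows rare events that dominate it. We also do not treat external traps or hard cores.
\end{remark}

\section{Estimates for the Excitation Hamiltonian}\label{sec3}

\subsection{Operator Bounds}
We use operators between spaces $\mathcal K\otimes\cF$, where $\mathcal K$ is $\C$, $\h_+$ or $\h\otimes\h$. Let $\cD$ be the set of vectors in the domain of all powers of $\cN$, and let $\cD_K=\{\psi\in\cD:K\psi\in\cD\}$. From now on $N$ is large and $|y|\le y_0$, with $y_0\le\frac14$ small.

For a family $X=X_N(y)$ we write $X=O(\delta_N)$ if the following holds. Both $X$ and $X^*$ map $\cD$ to $\cD$ and are strongly $C^1$ in $y$ there. For each $k$ there are $C$ and $k'$, independent of $N$ and $y$, such that
\[
 \|(\cN+1)^k\partial_y^jX^\sharp\psi\|\le C\delta_N\|(\cN+1)^{k'}\psi\|,\qquad j=0,1,\quad X^\sharp\in\{X,X^*\}.
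\]
Note that this notation includes one derivative in $y$. Such bounds multiply under composition. If $X$ changes $\cN$ by a bounded amount, it suffices to bound $X$ and $\partial_yX$ on each sector $\cN=n$ by $\delta_N$ times a polynomial in $n$.

We call $X$ even or odd if it commutes or anticommutes with $(-1)^\cN$. We write $\Oo(\delta_N)$ for an odd family that is $O(\delta_N)$.

If $\theta$ and $\partial_y\theta$ are bounded in $\ell^2$ and continuous in $y$, then $T(\theta)=O(1)$. This follows from the usual Gronwall bound for the moments of $\cN$ and from Duhamel's formula. The same argument gives, on bounded subsets of $\ell^2$,
\begin{equation}\label{Tcont}
 \|(T(\theta)-T(\theta'))\psi\|\le C\|\theta-\theta'\|_{\ell^2}\|(\cN+1)\psi\| .
\end{equation}

Let $f_N=f(N\cdot)$ and $w_N=w(N\cdot)$ on $[-\frac12,\frac12)^3$, and let $v=(V_N/2)^{1/2}$. Then $\|v\|_2\lesssim N^{-1/2}$ and $\|v\|_\infty\lesssim N$. Let $g_p$, $p\in2\pi\Z^3$, be the Fourier coefficients of $\check g=NV_Nf_N$, so that $g_0=g$. All these objects carry the indices $\sigma\tau$.

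\begin{lemma}\label{twobody}
We have $|g_p|\lesssim1$, $|g_p-g|\lesssim p^2/N^2$ and $\sum_p|g_p|^2\lesssim N^3$. The function $\tilde w(z)=\sum_pg_pe^{ipz}/(2p^2)$ satisfies
\begin{equation}\label{wtilde}
 |\tilde w(z)-Nw_N(z)|\lesssim1\qquad\text{on the support of }v .
\end{equation}
\end{lemma}
\begin{proof}
The first three bounds hold because $\check g=N^3(Vf)(N\cdot)$ is even, supported in $|z|\lesssim N^{-1}$ and bounded by $CN^3$. Next, $2\tilde w$ is the convolution of $\check g$ with the periodic Green function, which differs from $(4\pi|z|)^{-1}$ by a smooth function near $0$. Since $(8\pi|\cdot|)^{-1}*\check g=Nw(N\cdot)$, we obtain \eqref{wtilde}.
\end{proof}

We put
\[
 G_p=\big(g_{p,\sigma\tau}\sqrt{\varrho_\sigma\varrho_\tau}\big)_{\sigma,\tau},\quad
 \theta_p=-\tfrac14\log(1+2G_p/p^2),\quad
 \varepsilon_p^N=\sqrt{p^4+2p^2G_p},
\]
and $T=T(\theta)$. By \eqref{stab} and Lemma \ref{twobody}, $1+2G_p/p^2$ is uniformly positive. Hence the bounds
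\begin{equation}\label{symbols}
\begin{gathered}
 \Big|\theta_p+\frac{G_p}{2p^2}\Big|+\Big|\varepsilon^N_p-p^2-G_p+\frac{G_p^2}{2p^2}\Big|\lesssim|p|^{-4},\\
 \Big|\varepsilon_p^N-\sqrt{p^4+2p^2G(y)}\Big|\lesssim\frac{p^2}{N^2}
\end{gathered}
\end{equation}
hold, as do the same bounds for all $y$-derivatives. In particular $T=O(1)$, and $T$ is even. For fixed $N$ we have $(p^2\theta_p)\in\ell^2$, so $T$ and $T^*$ preserve $\cD_K$.

\subsection{Explicit Form of the Hamiltonian}
We write the interaction as a square. Let $\bx=(x,\sigma)$, $\bx'=(x',\tau)$ and $\bar\cN_\sigma=\min\{\cN_\sigma,N/8\}$, and put
\[
 q_{\sigma\tau}=(N_\sigma-\delta_{\sigma\tau}-\bar\cN_\sigma)^{1/2},\qquad q_\tau=(N_\tau-\bar\cN_\tau)^{1/2}.
\]
Define $\cA:\cF\to\h\otimes\h\otimes\cF$ and $L$ by
\[
 (\cA\psi)(\bx,\bx')=v_{\sigma\tau}(x-x')\big[b_\bx b_{\bx'}+q_{\sigma\tau}b_{\bx'}+q_{\tau\sigma}b_\bx+q_{\sigma\tau}q_\tau\big]\psi,\qquad L=K+\cA^*\cA .
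\]
When the cutoff is inactive, the bracket is the product of two annihilation operators on $\h$, expressed through the excitation maps. Therefore
\begin{equation}\label{exact}
 U_mH_NU_m^*\psi=L\psi\qquad\text{if }y=m/N,\ \psi\in\cD_K,\ \psi=\one(\cN\le N/16)\psi .
\end{equation}

Let $b:\cF\to\h_+\otimes\cF$ be the map $(b\psi)(\bx)=b_\bx\psi$, and let $\tilde b=T^*bT$. Define
\[
 (A\psi)(\bx,\bx')=v_{\sigma\tau}(x-x')b_\bx b_{\bx'}\psi,\qquad
 (\cV u)(\bx,\bx')=v_{\sigma\tau}(x-x')\big[\sqrt{N_\sigma}\,u(\bx')+\sqrt{N_\tau}\,u(\bx)\big]
\]
for $\psi\in\cF$ and $u\in\h_+\otimes\cF$. Then $A=O(N)$ and $\cV=O(1)$ are even, and $\tilde b=\Oo(1)$. We also write $f_N$ and $w_N$ for multiplication by $f_{N,\sigma\tau}(x-x')$ and $w_{N,\sigma\tau}(x-x')$.

The next proposition completes a square around the scattering solution. Completions of this kind were used in \cite{FS}, and in the Gross--Pitaevskii regime by Brooks \cite{Brooks}.

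\begin{prop}\label{square}
On $\cD_K$ we have
\begin{equation}\label{TLT}
 T^*LT=\cE_N(y)+\dG(\varepsilon^N_p)+(A+\Phi)^*(A+\Phi)-\tilde b^*\cV^*f_N\cV\tilde b+O(N^{-1}).
\end{equation}
Here $\Phi=\cV\tilde b+\Xi+O(N^{-1})$ with $\Xi=O(N^{-1/2})$ even, and
\begin{equation}\label{EN}
 \cE_N(y)=\frac N2\sum_{\sigma,\tau}\varrho_\sigma\varrho_\tau\int V_{\sigma\tau}(2f_{\sigma\tau}-f_{\sigma\tau}^2)-\frac12\sum_\sigma g_{\sigma\sigma}\varrho_\sigma+\frac12\sum_p\tr(\varepsilon^N_p-p^2-G_p).
\end{equation}
Moreover, for some $\beta_N$ bounded in $C^3$ uniformly in $N$,
\begin{equation}\label{EN2}
 \cE_N(y)=\cE_N(0)+N(\omega y+\chi y^2)+\beta_N(y),\qquad\beta_N(0)=0 .
\end{equation}
\end{prop}

\begin{proof}
We use $\cN_\sigma-\bar\cN_\sigma\le8\cN^2/N$. Taylor's formula gives $q_{\sigma\tau}=\sqrt{N_\sigma}+O(N^{-1/2})$ and $q_{\sigma\tau}q_\tau=\sqrt{N_\sigma N_\tau}+\rho_{\sigma\tau}$, where
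\[
 \rho_{\sigma\tau}=-\frac{\sqrt{N_\sigma N_\tau}}2\Big(\frac{\cN_\sigma+\delta_{\sigma\tau}}{N_\sigma}+\frac{\cN_\tau}{N_\tau}\Big)+O(N^{-1})=O(1).
\]
Split $\cA=\cA_0+\cA_1$ with
\[
 \cA_0=\sqrt{N_\sigma N_\tau}\,vf_N,\qquad
 \cA_1=v\big[b_\bx b_{\bx'}+q_{\sigma\tau}b_{\bx'}+q_{\tau\sigma}b_\bx+\sqrt{N_\sigma N_\tau}\,w_N+\rho_{\sigma\tau}\big].
\]
The terms linear in $b$ do not contribute to $\cA_0^*\cA_1$, since $\int b_\bx\,dx=0$. Put $\mu_\sigma=\sum_\tau g_{\sigma\tau}\varrho_\tau$. The contribution of $\rho$ to $\cA_0^*\cA_1+{\rm h.c.}$ is
\[
 \sum_{\sigma,\tau}G_{\sigma\tau}\rho_{\sigma\tau}=-\sum_\sigma\mu_\sigma\cN_\sigma-\frac12\sum_\sigma g_{\sigma\sigma}\varrho_\sigma+O(N^{-1}).
\]
Let $\cE'$ be the sum of the first two terms in \eqref{EN}. Since $f^2+2fw=2f-f^2$, we get
\[
 L=\cE'+K+\frac12\sum_p(b_p\cdot G_pb_{-p}+{\rm h.c.})-\sum_\sigma\mu_\sigma\cN_\sigma+\cA_1^*\cA_1+O(N^{-1}).
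\]
Expanding the square in the definition of $\cV$ gives
\[
 b^*\cV^*f_N\cV b=\sum_\sigma\mu_\sigma\cN_\sigma+\dG(G_p).
\]
The choice of $\theta$ gives the usual diagonalization
\[
 T^*\Big[K+\dG(G_p)+\frac12\sum_p(b_p\cdot G_pb_{-p}+{\rm h.c.})\Big]T=\dG(\varepsilon_p^N)+\frac12\sum_p\tr(\varepsilon^N_p-p^2-G_p).
\]
These three identities prove \eqref{TLT} with $\Phi=T^*\cA_1T-A$.

To estimate $\Phi$, write $T^*b_\bx T=b_\bx+d_\bx$. Since $\theta$ is bounded in $\ell^2$, we have $d_\bx=O(1)$ uniformly in $\bx$. The commutation relations give
\[
 T^*b_\bx b_{\bx'}T=b_\bx b_{\bx'}+d_\bx b_{\bx'}+d_{\bx'}b_\bx+d_\bx d_{\bx'}+\eta_{\sigma\tau}(x-x'),
 \qquad\eta(z)=\sum_pe^{ipz}\sinh\theta_p .
\]
By \eqref{symbols} and \eqref{wtilde}, $\eta_{\sigma\tau}+\sqrt{N_\sigma N_\tau}\,w_N$ and its $y$-derivative are bounded on the support of $v$. Define
\[
 \Xi=v\big[d_\bx b_{\bx'}+d_{\bx'}b_\bx+d_\bx d_{\bx'}+\eta_{\sigma\tau}+\sqrt{N_\sigma N_\tau}\,w_N+T^*\rho_{\sigma\tau}T\big].
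\]
This operator is even. For fixed $x-x'$ in the support of $v$, the bracket is $O(1)$ as a map into $L^2(dx')\otimes\cF$. Hence $\Xi=O(\|v\|_2)=O(N^{-1/2})$. The difference $\Phi-\cV\tilde b-\Xi$ consists of $vT^*(q_{\sigma\tau}-\sqrt{N_\sigma})b_{\bx'}T$ and its mirror image. These are $O(N^{-1})$ for the same reason.

Finally, \eqref{wtilde} gives $\sum_pg_p^2/(2p^2)=\int\check g\,\tilde w=N\int Vfw+O(1)$ for each $\sigma\tau$. We insert this and \eqref{symbols} in \eqref{EN}, and use $2f-f^2-fw=f$. Up to a function bounded in $C^3$, we find $\cE_N(y)=\frac N2\sum g_{\sigma\tau}\varrho_\sigma\varrho_\tau$. This is \eqref{EN2}.
\end{proof}

\section{Collapsing Estimates}\label{sec4}

In this section we show that the square in \eqref{TLT} replaces $V_N$ by $V_Nf_N$ and so cancels the term that follows it. Put
\[
 R_0=(K+1)^{-1},\quad H_0=K+1+A^*A,\quad R=H_0^{-1},\quad B=AR_0A^*,\quad \cS=(1+B)^{-1}.
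\]
These operators preserve $\cN$ and do not depend on $y$. They are well defined because $A$ is bounded on each sector. Since $B\ge0$, we have $\|\cS\|\le1$. The resolvent identity gives
\begin{equation}\label{resolvent}
 RA^*=R_0A^*\cS,\qquad R=R_0-R_0A^*\cS AR_0,\qquad 1-ARA^*=\cS .
\end{equation}

For a function $\psi$ of $n$ particles, let $\psi|_z$ be its restriction to $x_1=x_2+z$. Then
\begin{equation}\label{fubini}
 \|v(x_1-x_2)\psi\|\lesssim N^{-1/2}\sup_{z\in\operatorname{supp}v}\big\|\psi|_z\big\| ,
\end{equation}
for each choice of the internal states. This reduction to bounds on shifted diagonals is the one used in \cite{GM,CZ}.

\begin{lemma}\label{trace}
We have $AR_0=O(N^{-1/2})$, $RA^*=O(N^{-1/2})$ and $R=R_0+O(N^{-1})$.
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality in Fourier space gives $\|\psi|_z\|\lesssim\|(1-\Delta_{x_1})\psi\|$. The first bound now follows from \eqref{fubini}, and the others from \eqref{resolvent}.
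\end{proof}

On $\h_+\otimes\cF$ let $\Lambda=(1-\Delta\otimes1+1\otimes K)^{1/2}$.

\begin{prop}\label{collapse}
We have $(\cS-f_N)\cV\Lambda^{-1}=O(N^{-1}\log N)$.
\end{prop}

\begin{proof}
Since $\cS-f_N=\cS(w_N-Bf_N)$, it suffices to estimate $(Bf_N-w_N)\cV$. Let $u=u(\bx;\cdot)$ have $n-2$ particles in its Fock factor. For $i\ne j$, let $u_{ij}=u(\bx_j;\bx_{\hat\imath\hat\jmath})$, where $\bx_{\hat\imath\hat\jmath}$ lists the variables $\bx_1,\dots,\bx_n$ other than $\bx_i$ and $\bx_j$. Put
\[
 \psi_{ij}=R_0Q^{\otimes n}\big[\check g(x_i-x_j)u_{ij}\big].
\]
The definitions give
\begin{align*}
 Bf_N\cV u&=N^{-1/2}v(x_1-x_2)\sum_{i\ne j}\sqrt{\varrho_{\sigma_i}}\,\psi_{ij},\\
 w_N\cV u&=N^{-1/2}v(x_1-x_2)\,Nw_N(x_1-x_2)\big(\sqrt{\varrho_{\sigma_1}}u_{12}+\sqrt{\varrho_{\sigma_2}}u_{21}\big).
\end{align*}
The parameter $y$ enters only through $\sqrt{\varrho_\sigma}$. By \eqref{fubini}, \eqref{wtilde} and symmetry, it is enough to prove that, uniformly in $z$, $n$ and the internal states,
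\begin{align}
 \big\|\psi_{12}|_z-\tilde w(z)u_{12}\big\|&\lesssim\log N\,\|\Lambda u\|,\label{diag}\\
 \big\|\psi_{ij}|_z\big\|&\lesssim\|\Lambda u\|\qquad\text{if }\{i,j\}\ne\{1,2\}.\label{offdiag}
\end{align}
If all $p_l$ are nonzero, the Fourier coefficient of $\psi_{ij}$ is
\begin{equation}\label{fourier}
 \frac{g_{p_i}\,\hat u(p_i+p_j;p_{\hat\imath\hat\jmath})}{1+p_1^2+\dots+p_n^2}.
\end{equation}
Otherwise it vanishes.

For \eqref{diag}, let $P=p_1+p_2$ and $\kappa^2=1+p_3^2+\dots+p_n^2$. The map $u\mapsto\psi_{12}|_z$ is the Fourier multiplier
\[
 \sum_{p\ne0,P}\frac{g_pe^{ipz}}{p^2+(P-p)^2+\kappa^2},
\]
and $\Lambda^2$ is the multiplier $P^2+\kappa^2$. The denominator is at least $c(p^2+\Lambda^2)$, so
\[
 \Big|\frac1{p^2+(P-p)^2+\kappa^2}-\frac1{2p^2}\Big|\lesssim\frac{\Lambda}{|p|^3}+\frac{\Lambda^2}{p^2(p^2+\Lambda^2)} .
\]
The second term sums to at most $C\Lambda$. For the first, Lemma \ref{twobody} gives $\sum_p|g_p||p|^{-3}\lesssim\log N$, using the Cauchy--Schwarz inequality for $|p|>N$. The omitted term $p=P$ of $\tilde w$ is bounded. This proves \eqref{diag}.

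For \eqref{offdiag} we use a Schur test of the type known from point interactions \cite{DFT}. Choose $l\in\{1,2\}\setminus\{i,j\}$ and $l'\in\{i,j\}\setminus\{1,2\}$, and put $q=p_l$ and $k=p_{l'}$. Let $\pi$ consist of the momenta with indices outside $\{1,2,i,j\}$, together with the following:
\begin{itemize}
\item the total momentum of the three particles, if the two pairs overlap;
\item the sums $p_1+p_2$ and $p_i+p_j$, if the two pairs are disjoint.
\end{itemize}
Then $(q,k,\pi)$ parametrizes $(p_1,\dots,p_n)$. The argument of $\hat u$ in \eqref{fourier} is in bijection with $(q,\pi)$, and $\Lambda\ge\langle q\rangle$ there. The Fourier variable $(p_1+p_2,p_3,\dots,p_n)$ of $\psi_{ij}|_z$ is in bijection with $(k,\pi)$, and restriction is summation over $q$ with a phase. So for fixed $\pi$, the map $\Lambda u\mapsto\psi_{ij}|_z$ has a kernel bounded by a multiple of
\[
 \mathsf K(k,q)=\langle q\rangle^{-1}(1+q^2+k^2)^{-1}.
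\]
In three dimensions,
\[
 \sum_q\mathsf K(k,q)\langle q\rangle^{-3/2}\lesssim\langle k\rangle^{-3/2},\qquad
 \sum_k\mathsf K(k,q)\langle k\rangle^{-3/2}\lesssim\langle q\rangle^{-3/2}.
\]
Hence $\mathsf K$ is bounded on $\ell^2$, and \eqref{offdiag} follows.
\end{proof}

We cannot apply Proposition \ref{collapse} directly to $\tilde b$, because $\sinh\theta_p\sim p^{-2}$ is uniformly bounded only in Sobolev spaces of order below $\frac12$. We interpolate instead.

\begin{cor}\label{Theta}
Let $\Theta=\cV^*(\cS-f_N)\cV$. Then $\Theta=O(1)$, and for every $0<\alpha<\frac12$,
\[
 \tilde b^*\Theta\tilde bR_0=O(N^{-\alpha}),\qquad R_0\tilde b^*\Theta\tilde bR_0=O(N^{-2\alpha}).
\]
\end{cor}
\begin{proof}
The operators $\Theta$ and $\partial_y\Theta$ are self-adjoint, bounded and preserve $\cN$. Proposition \ref{collapse} shows that $\Theta\Lambda^{-1}$ and $\Lambda^{-1}\Theta$ are $O(N^{-1}\log N)$. Fix $a\in(\alpha,\frac12)$. The three lines theorem, applied on each sector, gives
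\[
 \Theta\Lambda^{-a}=O(N^{-\alpha}),\qquad\Lambda^{-a}\Theta\Lambda^{-a}=O(N^{-2\alpha}).
\]
It remains to check that $\Lambda^a\tilde bR_0=O(1)$. The $p$-th component of $\Lambda^a\tilde b$ is
\[
 \cosh\theta_p\,b_p(1+K)^{a/2}+\sinh\theta_p\,b^*_{-p}(1+2p^2+K)^{a/2}.
\]
The claim follows because $\sum_p|p|^{2a}(|\theta_p|^2+|\partial_y\theta_p|^2)\lesssim\sum_p|p|^{2a-4}<\infty$.
\end{proof}

\section{Fock Space Estimates}\label{sec5}

Let $\Gamma=\Gamma(y)$ be the second quantization of the rotation that takes $\be_\pm(0)$ to $\be_\pm(y)$. It is $O(1)$, it commutes with $K$ and $\cN$, and
\[
 \Gamma^*\dG\big(\sqrt{p^4+2p^2G(y)}\big)\Gamma=\D(y).
\]
We study the operator
\[
 \cL=\Gamma^*T^*LT\Gamma-\cE_N(y).
\]

\begin{remark}
We first explain the strategy. The difference $\cL-\D$ is not small, even on smooth vectors, since it contains $A=O(N)$. We compose $\cL$ with an operator $P$ that inserts the short-range correlations, so that $\cL P$ is a small perturbation of $\D R_0$. Each iteration loses powers of $\cN$, so we do not attempt to sum any series. Instead we stop after finitely many terms, when the gain in $N$ exceeds the polynomial loss, and we control the remainder by unitarity. Chong and Zhao \cite[Section 6]{CZ} used such a truncated iteration for $\beta<1$, with the gain $N^{(\beta-1)/2}$ per step. At $\beta=1$ the gain comes from Section \ref{sec4}.
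\end{remark}

\subsection{Reduction to Bounded Operators}

\begin{prop}\label{reduce}
There is an operator $P:\cD\to\cD_K$ such that $P=R_0+P_1$ and $\cL P=\D R_0+L_1$, where
\[
 P_1=\Oo(N^{-1/2})+O(N^{-1}),\qquad L_1=L_2+\Oo(N^{-1/2})+O(N^{-1}).
\]
For every $0<\alpha<\frac12$ we have $L_2=O(N^{-\alpha})$ and $R_0L_2=O(N^{-2\alpha})$.
\end{prop}

\begin{proof}
We argue for $\tilde\cL=T^*LT-\cE_N(y)$ and conjugate by $\Gamma$ at the end. Let $X=RA^*\Phi$. By Lemma \ref{trace} and Proposition \ref{square},
\[
 X=\Oo(N^{-1/2})+O(N^{-1}).
\]
The last identity in \eqref{resolvent} gives
\[
 K+1+(A+\Phi)^*(A+\Phi)=(1+X^*)H_0(1+X)+\Phi^*\cS\Phi .
\]
Therefore $\tilde\cL=(1+X^*)H_0(1+X)+W$, where
\begin{align*}
 W&=\dG(\varepsilon_p^N-p^2)-1+\Phi^*\cS\Phi-\tilde b^*\cV^*f_N\cV\tilde b+O(N^{-1})\\
  &=\dG(\varepsilon_p^N-p^2)-1+\tilde b^*\Theta\tilde b+\Oo(N^{-1/2})+O(N^{-1}).
\end{align*}
The odd term is $\Xi^*\cS\cV\tilde b+{\rm h.c.}$ The first three terms of the second line are even and $O(1)$.

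Now define
\[
 P=(1-X+X^2-X^3+X^4)R .
\]
The operators $R$ and $X$ map $\cD$ into $\cD_K$, and hence so does $P$. By Lemma \ref{trace}, $P=R_0-XR_0+O(N^{-1})$. Since $H_0X=A^*\Phi=O(N)$, we have
\[
 H_0(1+X)P=H_0(1+X^5)R=1+A^*\Phi X^4R=1+O(N^{-1}).
\]
It follows that
\begin{align*}
 \tilde\cL P&=1+X^*+WP+O(N^{-1})\\
 &=1+\big(\dG(\varepsilon^N_p-p^2)-1\big)R_0+\tilde b^*\Theta\tilde bR_0+\Oo(N^{-1/2})+O(N^{-1}).
\end{align*}
The first two terms add up to $\dG(\varepsilon_p^N)R_0$. By \eqref{symbols}, this is $\dG(\sqrt{p^4+2p^2G(y)})R_0+O(N^{-2})$. We conjugate by $\Gamma$, put $L_2=\Gamma^*\tilde b^*\Theta\tilde bR_0\Gamma$, and apply Corollary \ref{Theta}.
\end{proof}

\subsection{Approximate Invariant Subspaces}
Let $E$ be an eigenvalue of $\D(0)$, with eigenspace $\cF_E$ and projection $\Pi$. The space $\cF_E$ is finite dimensional and is spanned by occupation number vectors. In particular $\Pi$ commutes with $K$, $\cN$ and $\D(y)$. We write $\D_E=\D(y)\Pi$. In this subsection, the constants and the lower bound on $N$ may depend on $E$ and $M$.

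\begin{prop}\label{quasi}
Let $M\ge2$ be an integer. For $|y|\le y_E$ and large $N$ there are an isometry $I_E(y):\cF_E\to\cD_K$ and a self-adjoint operator $h_E(y)$ on $\cF_E$ such that
\begin{equation}\label{quasimode}
 \cL I_E=I_Eh_E+O(N^{-M}),\qquad I_E=\Pi+O(N^{-1/3}),
\end{equation}
and
\begin{equation}\label{hgeneral}
 \|h_E(0)-E\|\lesssim N^{-1/2},\qquad\|\partial_yh_E(y)\|\lesssim1 .
\end{equation}
If $g$ is non-resonant, then for every $0<\alpha<\frac12$,
\begin{equation}\label{hNR}
 h_E=\D_E+O(N^{-2\alpha}).
\end{equation}
\end{prop}

\begin{proof}
We iterate Bloch's equation of degenerate perturbation theory \cite{Bloch} a finite number of times. For expansions of this kind in the mean-field scaling, see \cite{BPS}. Let $\frac13\le\alpha<\frac12$. The construction does not depend on $\alpha$.

We look for $Y=(K+1)\Pi+Y'$ and $h=\D_E+r$, with $Y':\cF_E\to\cF_E^\perp$ and $r:\cF_E\to\cF_E$. By Proposition \ref{reduce},
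\begin{equation}\label{bloch}
 \cL PY-PYh=-r+(\D R_0Y'-R_0Y'\D_E)+F(Y',r),
\end{equation}
where
\[
 F(Y',r)=L_1Y-P_1Y(\D_E+r)-R_0Y'r .
\]

We first invert the middle term of \eqref{bloch}. Let $\nu$ run over the occupation number basis of $\cF_E$, and write $\D(y)\nu=E_\nu(y)\nu$. We have $K\lesssim\D(0)$ and $|\D'(y)|\lesssim\D(0)$, and $E$ is isolated in the spectrum of $\D(0)$. Hence, for $y_E$ small enough,
\[
 |\D(y)-E_\nu(y)|\ge c(K+1)\qquad\text{on }\cF_E^\perp .
\]
For a map $F:\cF_E\to\cF$, define $\mathcal GF$ by
\[
 (\mathcal GF)\nu=(K+1)(\D-E_\nu)^{-1}(1-\Pi)F\nu .
\]
Then $F=O(\delta)$ implies $\mathcal GF=O(\delta)$, and $\D R_0\,\mathcal GF-R_0(\mathcal GF)\D_E=(1-\Pi)F$.

Starting from $Y_0'=0$ and $r_0=0$, we set
\[
 F_j=F(Y'_j,r_j),\qquad r_{j+1}=\Pi F_j,\qquad Y'_{j+1}=-\mathcal GF_j .
\]
Since $L_1$ and $P_1$ are $O(N^{-\alpha})$, induction shows that $Y_j'$, $r_j$ and $F_j$ are $O(N^{-\alpha})$. Every term of $F_j-F_{j-1}$ contains one of the differences $Y_j'-Y'_{j-1}$ and $r_j-r_{j-1}$, and a factor $O(N^{-\alpha})$. Hence
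\[
 F_j-F_{j-1}=O(N^{-(j+1)\alpha}).
\]
For $(Y',r)=(Y'_j,r_j)$, the right side of \eqref{bloch} is exactly $F_j-F_{j-1}$. We stop at $j=3M$ and put $I=PY$. Then
\[
 \cL I=Ih+O(N^{-M}),\qquad I=\Pi+O(N^{-\alpha}).
\]

Next we estimate $r=r_j$. We have $r=r_1+O(N^{-2\alpha})$ with
\[
 r_1=\Pi\big(L_1-P_1\D_E\big)(K+1)\Pi .
\]
Since $\Pi L_2=(K+1)\Pi R_0L_2=O(N^{-2\alpha})$, we find
\[
 r=\Pi\,\Oo(N^{-1/2})\,\Pi+O(N^{-2\alpha}).
\]
So $r=O(N^{-1/2})$ in all cases. If $g$ is non-resonant, then $\cN$ is constant on $\cF_E$. The odd term then vanishes, and $r=O(N^{-2\alpha})$.

It remains to normalize. Let $\Sigma=I^*I=1+O(N^{-\alpha})$ on $\cF_E$, and put $I_E=I\Sigma^{-1/2}$ and $h'=\Sigma^{1/2}h\Sigma^{-1/2}$. Then $\cL I_E=I_Eh'+O(N^{-M})$. Since $I_E^*\cL I_E$ is self-adjoint, $h'$ differs from $h_E=\frac12(h'+h'^*)$ by $O(N^{-M})$. This proves \eqref{quasimode} and $h_E=O(1)$.

Wherever $\D_E$ is a scalar, $h'=\D_E+\Sigma^{1/2}r\Sigma^{-1/2}$. This is the case at $y=0$, which gives \eqref{hgeneral}. For non-resonant $g$ it is the case for all $y$, which gives \eqref{hNR}.
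\end{proof}

We now return to the $N$-particle space. Let $\one_\le=\one(\cN\le N/16)$, and for $y=m/N$ define
\[
 \mathcal I_{E,m}=U_m^*\one_\le T\Gamma I_E(y),\qquad \mathsf H_E(y)=\cE_N(y)+h_E(y).
\]

\begin{cor}\label{Nbody}
For fixed $\ell$, uniformly in $|m|\le\ell\sqrt N$ and in operator norm on $\cF_E$,
\[
 \|H_N\mathcal I_{E,m}-\mathcal I_{E,m}\mathsf H_E(m/N)\|\lesssim N^{-M},\qquad
 \|U_m\mathcal I_{E,m}-T_\infty\Pi\|\to0 .
\]
\end{cor}
\begin{proof}
By \eqref{exact} and \eqref{quasimode}, the first bound reduces to an estimate of $[L,\one_\le]T\Gamma I_E$. The operator $L-K=\cA^*\cA$ is $O(N^2)$ and changes $\cN$ by at most two. So the commutator equals $[L-K,\one_\le]\one(\cN>N/16-2)$, which is $O(N^{-k})$ for every $k$.

For the second claim, dominated convergence gives $\theta\to\theta^\infty$ in $\ell^2$ as $N\to\infty$ and $y\to0$. We conclude by \eqref{Tcont}, \eqref{quasimode} and $\Gamma(0)=1$.
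\end{proof}

\section{Proofs of the Main Results}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
Write $\xi=\sum_ET_\infty\phi_E$ with $\phi_E\in\cF_E$. For fixed $\ell$ and large $N$, define
\begin{equation}\label{approx}
 \Psi_N^\ell(t)=\sum_{|m|\le\ell\sqrt N}\ \sum_{E\le\ell}\zeta_N(m)\,|m\rangle\otimes T_\infty e^{-it\mathsf H_E(m/N)}\phi_E .
\end{equation}
We claim that
\begin{equation}\label{master}
 \lim_{\ell\to\infty}\limsup_{N\to\infty}\sup_{|t|\le N^{M-1}}\|\cU\Psi_N(t)-\Psi_N^\ell(t)\|=0 .
\end{equation}
Consider the $N$-particle vector
\[
 \tilde\Psi(t)=\sum_{|m|\le\ell\sqrt N}\sum_{E\le\ell}\zeta_N(m)\,\mathcal I_{E,m}e^{-it\mathsf H_E(m/N)}\phi_E .
\]
The sectors with different $m$ are orthogonal, and the sum over $E$ is finite. Corollary \ref{Nbody} therefore gives, uniformly in $t$,
\[
 \|\cU\tilde\Psi(t)-\Psi_N^\ell(t)\|\to0,\qquad\|(i\partial_t-H_N)\tilde\Psi(t)\|\le C_\ell N^{-M}.
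\]
By unitarity,
\[
 \|\Psi_N(t)-\tilde\Psi(t)\|\le\|\Psi_N(0)-\tilde\Psi(0)\|+C_\ell|t|N^{-M}.
\]
The first term vanishes in the double limit, by \eqref{data} and $\|J_z\zeta_N\|^2=N/4$. This proves \eqref{master}.

The Fock component of $\Psi_N^\ell(t)$ lies in a finite dimensional space that depends only on $\ell$. Since $M$ is arbitrary, \eqref{tight} follows.

For the remaining claims take $M=3$ and $\cE_N=\cE_N(0)$. Let $|m|\le\ell\sqrt N$. By \eqref{EN2} and \eqref{hgeneral},
\[
 \Big\|\mathsf H_E(m/N)-\Big(\cE_N+\omega m+\frac{\chi m^2}N+E\Big)\Big\|\le C_\ell N^{-1/2}.
\]
For $|t|\le t_N=o(\sqrt N)$ we may thus replace $\mathsf H_E$ in \eqref{approx} by the expression in parentheses, at the cost $o(1)$. Letting $\ell\to\infty$ completes the proof of Theorem \ref{thm1}.

Now let $g$ be non-resonant, and put
\[
 \omega_N=\omega+\frac{\beta_N'(0)}N,\qquad\chi_N=\chi+\frac{\beta_N''(0)}{2N}.
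\]
On $T_\infty\cF_E$ let $r_N=T_\infty(h_E(0)-E)T_\infty^*$ if $N$ is large enough for $h_E$ to be defined, and $r_N=0$ otherwise. The bound \eqref{hNR} includes the $y$-derivative, so
\[
 \|h_E(y)-\D_E(y)-(h_E(0)-E)\|\le C_EN^{-2\alpha}|y| .
\]
Expand $\beta_N$ and $\D_E$ to second order at $y=0$. For $|m|\le\ell\sqrt N$, the operator $T_\infty\mathsf H_E(m/N)T_\infty^*$ then differs from the restriction of $H_{\rm eff}$ to $|m\rangle\otimes T_\infty\cF_E$ by at most
\[
 C_\ell\big(N^{-2\alpha-1/2}+N^{-3/2}\big).
\]
Given $\gamma<\frac32$, choose $\alpha<\frac12$ with $2\alpha+\frac12>\gamma$. Theorem \ref{thm2} follows from \eqref{master}. \qed

\subsection{Estimates for the Collective Spin}
We have $\cU S_z=J_z\cU$. The operator $S_+=S_x+iS_y$ maps the sector $m$ to the sector $m+1$, and
\[
 U_{m+1}S_+U_m^*=\sqrt{(N_1+1-\cN_1)(N_2-\cN_2)}+\sum_pb_{p1}^*b_{p2}.
\]
A similar formula holds for $S_-$. Let $\pi_k=\one(\cN\le k)\one(|J_z|\le N/4)$. For large $N$ its range lies in the range of $\cU$, and for every unit vector $\mathbf n$,
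\begin{equation}\label{spin}
 \|(\cU\,\mathbf n\cdot\mathbf S\,\cU^*-\mathbf n\cdot\mathbf J)\pi_k\|\le C(k+1).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor1}]
The operators $S_+$ and $J_+$ have norm at most $N$. By \eqref{tight}, \eqref{spin} and the conservation of $S_z$,
\[
 \cC_N(t)=\tfrac2N\ip{\cU\Psi_N(t)}{J_+\cU\Psi_N(t)}+o(1)
\]
uniformly in $|t|\le N^2$.

For (a) we insert \eqref{approx}. The operator $J_+$ couples only neighbouring values of $m$. By \eqref{EN2} and \eqref{hgeneral},
\[
 \Big\|\mathsf H_E\Big(\frac{m+1}N\Big)-\mathsf H_E\Big(\frac mN\Big)-\omega-\frac{\chi(2m+1)}N\Big\|\le\frac{C_\ell}N .
\]
So for $t=o(N)$ the result is the same as for $e^{-itH_{\rm tw}}\zeta_N$, up to errors that vanish as $N\to\infty$ and then $\ell\to\infty$. Now apply \eqref{cos}.

For (b) we use Theorem \ref{thm2}. On $T_\infty\cF_E$ the operators $D_1$ and $D_2$ are scalars $d_1$ and $d_2$. By \eqref{cos}, this eigenspace contributes
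\[
 \|\phi_E\|^2e^{it(\omega_N+d_1/N)}\cos^{N-1}\Big(\frac{\chi_Nt}N+\frac{d_2t}{N^2}\Big).
\]
The function $\cos^{N-1}$ has Lipschitz constant at most $C\sqrt N$, and $t/N^2=o(N^{-1/2})$. Hence $d_2$ may be dropped. We sum over $E$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The first claim follows from Corollary \ref{cor1}(a). Let $\zeta=e^{-itH_{\rm tw}}\zeta_N$, and let $\mathbf n_N$ attain \eqref{KU} with $\kappa=\chi s$. Put
\[
 \Psi'=e^{-it\cE_N}\cU^*\pi_k\big(\zeta\otimes e^{-it\HB}\xi\big).
\]
The binomial tail $\|\one(|J_z|>N/4)\zeta\|$ is exponentially small. So \eqref{spin} gives
\[
 \|\mathbf n_N\cdot\mathbf S\,\Psi'\|\le\|\mathbf n_N\cdot\mathbf J\zeta\|+C(k+1).
\]
The expectation in the corollary is at most
\[
 4N^{-1/3}\|\mathbf n_N\cdot\mathbf S\,\Psi'\|^2+2L\|\Psi_N(t)-\Psi'\| .
\]
We let $N\to\infty$ and then $k\to\infty$. The last term vanishes by Theorem \ref{thm1}, and the first is controlled by \eqref{KU}.
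\end{proof}

\subsection{Proof of Proposition \ref{ground}}
We first identify the ground state. Sections \ref{sec3}--\ref{sec5} apply without change to one internal state, with $\varrho=1$, $\Gamma=1$ and no parameter $y$. Let $H$ and $U$ be the Hamiltonian and the excitation map in this case, and drop the indices from $V_{11}$ and $g_{11}$. Corollary \ref{Nbody} with $E=0$ gives vectors $\tilde\psi_N$ such that
\begin{equation}\label{onecomp}
 \|(H-\cE_N)\tilde\psi_N\|\to0,\qquad U\tilde\psi_N\to\xi^0:=T\big(-\tfrac14\log(1+2g/p^2)\big)\Omega .
\end{equation}

We compare $\cE_N$ with Theorem \ref{HST}. Let $B_0=v(-\Delta)^{-1}Qv\ge0$ on $L^2(\T)$. The equation for $\varphi$ gives $(1+B_0)v(1+\varphi)=v$, and therefore
\[
 4\pi a_N/N=\ip{v}{(1+B_0)^{-1}v}.
\]
For $k_0=vf_N$, the residual $(1+B_0)k_0-v=v(\tilde w/N-w_N)$ has squared norm $O(N^{-3})$ by \eqref{wtilde}. Hence
\begin{align*}
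 4\pi a_NN&=N^2\big(2\ip v{k_0}-\ip{k_0}{(1+B_0)k_0}\big)+O(N^{-1})\\
 &=\frac N2\int V(2f-f^2)-\sum_p\frac{g_p^2}{4p^2}+O(N^{-1}).
\end{align*}
By \eqref{EN}, \eqref{symbols} and dominated convergence, $\cE_N$ equals the ground state energy up to $o(1)$. The uniform gap and \eqref{onecomp} now imply $U\psi_N\to\xi^0$ for a suitable phase of $\psi_N$.

Next we apply the pulse. The second quantization of $u\mapsto u\otimes\be$ takes $\xi^0$ to $T(\theta^0)\Omega$. To prove \eqref{data}, it suffices by density and isometry to treat the case where $U\psi_N$ is a fixed vector with $k$ excitations. The remaining $N-k$ atoms are then in the constant state $\be$. On the subspace $\cN_1=k_1$, the spin factor of $\cU\Psi_N(0)$ is
\[
 m\mapsto2^{-(N-k)/2}\binom{N-k}{N_1-k_1}^{1/2}.
\]
By the local limit theorem, its distance from $\zeta_N$ tends to zero. This proves \eqref{data}.

We turn to $\cR$. The vector $T_\infty^*\xi$ is annihilated by the operators
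\[
 T_\infty^*T(\theta^0)\,b_p\,T(\theta^0)^*T_\infty=\tfrac12e^{-\theta_p^0}e^{\theta_p^\infty}\big[(M_p+1)b_p-(M_p-1)b^*_{-p}\big].
\]
It is therefore a multiple of $\prod_{\{p,-p\}}\exp(b_p^*\cdot Z_pb_{-p}^*)\Omega$. The operator $e^{is\D'(0)}$ replaces $Z_p$ by $u_pZ_pu_p$. The Gaussian overlap formula
\[
 \ip{e^{b_p^*\cdot Zb_{-p}^*}\Omega}{e^{b_p^*\cdot Z'b_{-p}^*}\Omega}=\det(1-Z^*Z')^{-1}
\]
gives the product in \eqref{product}. We have $\|Z_p\|<1$ and
\begin{equation}\label{Zp}
 Z_p=\frac{G(0)-g_{11}|\be\rangle\langle\be|}{2p^2}+O(|p|^{-4}).
\end{equation}
Each factor in \eqref{product} has modulus at least $(1-\|Z_p\|^2)^2(1+\|Z_p\|^2)^{-2}$. Since $\sum_p\|Z_p\|^2<\infty$, we obtain $\inf|\cR|>0$.

Finally, at $y=0$ we have $(\tr G)'=g_{11}-g_{22}$ and $(\det G)'=0$. It follows that
\[
 \lambda_\pm'=\pm\frac{(g_{11}-g_{22})\lambda_\pm}{\lambda_+-\lambda_-},\qquad
 \varepsilon'_{p,\pm}=\lambda_\pm'\Big(1+\frac{2\lambda_\pm}{p^2}\Big)^{-1/2}.
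\]
If $g_{11}=g_{22}$, then $D_1=0$ and $\cR\equiv1$.

Let $g_{11}\ne g_{22}$ with $g$ non-resonant, and suppose that $|\cR(s)|=1$ for some $s\neq0$. Then $T_\infty^*\xi$ is an eigenvector of $e^{is\D'(0)}$. Its vacuum component is nonzero, so $u_pZ_pu_p=Z_p$ for all $p$. The numerator in \eqref{Zp} does not vanish. Hence there are signs $j,k$ with $\ip{\be_j}{Z_p\be_k}\ne0$ for all large $p$, and for these $p$ we have
\[
 s(\varepsilon'_{p,j}+\varepsilon'_{p,k})\in2\pi\Z .
\]
The left side converges as $|p|\to\infty$, so it is eventually constant. Its coefficient of $p^{-2}$ must then vanish, that is, $\lambda_j'\lambda_j+\lambda_k'\lambda_k=0$. If $j\ne k$, this means $\lambda_+^2=\lambda_-^2$, which contradicts $\lambda_+>\lambda_-$ and $\tr G>0$. If $j=k$, it means $\lambda_j=0$. Then $\varepsilon_{p,j}=p^2\in4\pi^2\Z$, which contradicts non-resonance. \qed

\end{document}
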